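# First-order convergence of discretized optimal transport without regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For bounded densities, we prove that the semi-discrete and fully discrete approximations of an optimal transport map on a mesh of size $h$ have error $O(h^{1/p})$ in $L^p$, for every $1\le p<\infty$. These rates are optimal. The map may be discontinuous, and no convexity of the supports or curvature condition on the cost is needed. For densities also bounded below on Lipschitz domains, the potentials converge uniformly at the rate $h\log(1/h)$ in every dimension. Both results follow from a quantitative substitute for the comparison principle. The same principle gives error estimates for monotone wide-stencil schemes for the second boundary value problem for the Monge–Ampère equation, including Hamfeldt's scheme.

## 1. Introduction

### 1.1 Earlier results

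Quadratic optimal transport leads to the problem
$$g(\nabla u)\det D^2u=f,\qquad u\text{ convex},\qquad \nabla u(X)\subset\overline Y .$$
Hamfeldt [H] showed that this problem has no comparison principle, but that subsolutions of a suitable reformulation are already solutions. She deduced that monotone, consistent, underestimating schemes converge. This theorem, like those of [BD, BM, LR], gives no rate. Rates are known for the Dirichlet problem, where comparison holds [NZ]. I know of none for wide-stencil schemes for the transport problem.

Rates are known for methods that replace one or both marginals by Dirac masses on a mesh of size $h$.

- **With regularity.** The $L^2$ error of the map is $O(h^{1/2})$ if $u$ is uniformly convex (Berman [B]) or $C^{1,1}$ (Li–Nochetto [LN]). First-order bounds hold if it is both [MBNW].
- **Without regularity.** Berman obtained $h^{1/2^d}$ for convex targets. The stability theory developed in [DM, LMe], with sharp $W_1$ exponents due to Mérigot [M] and Ford [F], gives $h^{1/4}$ in $L^2$ and $h^{1/2}$ in $L^1$.
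- **A fixed log-concave source on a convex body.** The sharp $W_2$ estimates of [O] and Letrouit–Manole [LMa] give $h^{1/3}$ for maps and $h$ for potentials, both in $L^2$. Interpolation turns the latter into $h^{2/(d+2)}$ in $L^\infty$.

We obtain $h$ in $L^1$ and $h^{1/2}$ in $L^2$ for maps, and $h\log(1/h)$ in $L^\infty$ for potentials.

### 1.2 Conventions

Let $d\ge2$. All marginals are probability measures supported in $\overline B_R\subset\mathbb R^d$, and $B=\overline B_{R+6}$. Optimal plans maximize $\int b\,d\pi$, where $b\in C^2(\mathbb R^d\times\mathbb R^d)$. The quadratic cost corresponds to $b=x\cdot y$. Fix $L\ge1$ bounding the first and second derivatives of $b$ on $B\times B$.

*Potentials* for $(\mu,\nu)$ are $L$-Lipschitz functions $u,v$ on $B$ such that $u+\frac L2|\cdot|^2$ and $v+\frac L2|\cdot|^2$ are convex and
$$u(x)+v(y)\ge b(x,y)\quad\text{on }B\times B,$$
with equality on the support of every optimal plan. Any continuous dual solution $(\varphi,\psi)$ on the supports extends to such a pair by
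$$u=\max_{y\in\operatorname{spt}\nu}\big(b(\cdot,y)-\psi(y)\big),\qquad v=\max_{x\in B}\big(b(x,\cdot)-u(x)\big).$$

Write $\mu'\sim_{h,\varepsilon}\mu$ if some coupling of $\mu$ and $\mu'$ gives mass at most $\varepsilon$ to $\{|x-x'|>h\}$. Thus $\sim_{h,0}$ means $W_\infty\le h$, and $\sim_{0,\varepsilon}$ means total variation distance at most $\varepsilon$.

Call $\mu$ *nondegenerate on $X$* if $X$ is a finite disjoint union of bounded Lipschitz domains, and $\mu$ has a density that lies between two positive constants on $X$ and vanishes elsewhere.

Put $\ell(t)=t\log(2+1/t)$ and $\ell(0)=0$. Constants $C,c>0$ depend only on $d,R,L$ and the domains and bounds in the hypotheses.

### 1.3 The main estimates

**Theorem 1 (quantitative comparison).** Let $\mu$ have a bounded density and let $\mu'\sim_{h,\varepsilon}\mu$. Assume one of the following:

- **(A)** $\nu$ is arbitrary and $\nu'\sim_{0,\varepsilon}\nu$;
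- **(B)** $\nu$ has a bounded density and $\nu'\sim_{h,\varepsilon}\nu$.

Let $(u,v)$ and $(u',v')$ be any potentials for $(\mu,\nu)$ and $(\mu',\nu')$. Then
$$\|\nabla u-\nabla u'\|_{L^1(\mu)}\le C(h+\sqrt\varepsilon).\tag{1}$$
Suppose further that $\mu$ is nondegenerate on a connected set $X$ and, in case (B), that $\nu$ is nondegenerate on a possibly disconnected set. Then
$$\|\nabla u-\nabla u'\|_{L^1(\mu)}\le C\big(h+\ell(\varepsilon)\big),\tag{2}$$
$$\operatorname{osc}_X(u-u')\le C\,\ell(h+\varepsilon^{1/d}).\tag{3}$$

To discretize $\mu$, partition its support into Borel cells $A_i$ of diameter at most $h$, choose $x_i\in A_i$, and put $\mu_h=\sum\mu(A_i)\delta_{x_i}$.

**Corollary 2 (optimal rates).** Let $\mu$ have a bounded density. Either let $\nu_h=\nu$ be arbitrary, or let $\nu$ have a bounded density and discretize it in the same way. Assume $|\nabla_xb(x,y)-\nabla_xb(x,y')|\ge c|y-y'|$ on $\overline B_R$, so that the optimal plan $\pi$ is induced by a map $T$.

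Let $\pi_h$ be any optimal plan for $(\mu_h,\nu_h)$. On $A_i$, let $T_h$ be the barycenter of the mass that $\pi_h$ sends from $x_i$. Then
$$W_1(\pi_h,\pi)\le Ch,\qquad \|T_h-T\|_{L^p(\mu)}\le Ch^{1/p}\quad(1\le p<\infty).$$
Under the additional hypotheses of (3), any discrete potential $u_h$ satisfies $\operatorname{osc}_X(u_h-u)\le C\ell(h)$.

**Sharpness.** Let $\mu$ be uniform on $(-1,1)^d$ and $T(x)=x+\operatorname{sgn}(x_1)e_1$. Use a uniform cubic mesh with an odd number of cells per side. The jump of $T$ bisects a layer of cells, so every piecewise constant map has $L^p$ error at least $ch^{1/p}$.

Translating $\mu$ when $\mu=\nu=\nu'$ is uniform on a cube makes the left sides of (1)–(3) of order $h$. For $\mu=\mu'$ uniform on the unit ball, the potentials $|x|$ and $\max(|x|,\varepsilon^{1/d})$ show that the powers of $\varepsilon$ in (2) and (3) are optimal. I do not know whether the logarithms are necessary.

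If one marginal is log-concave, the other can be discretized however singular it is.

**Theorem 3.** Let $b=x\cdot y$. Let $\mu$ be nondegenerate on a convex set $X$, with log-concave density, and let $\nu$ be arbitrary. If $W_\infty(\mu,\mu')\le h$ and $W_\infty(\nu,\nu')\le h$, then
$$\operatorname{osc}_X(u-u')\le C\ell(h),\qquad \|\nabla u-\nabla u'\|_{L^2(\mu)}\le C\ell(h)^{1/2}.$$

We may exchange the marginals, since the Legendre transform is a contraction in the sup norm. It follows that the semi-discrete method for $\det D^2u=m$, $\partial u(\mathbb R^d)\subset\overline Y$, with $Y$ convex, converges uniformly at the rate $h\log(1/h)$ for *every* compactly supported measure $m$ of mass $|Y|$.

### 1.4 Monotone finite difference schemes

Now let $b=x\cdot y$, $T=\nabla u$, $Q=[0,1]^d$, $1/h\in\mathbb N$ and $\mathcal G=h\mathbb Z^d\cap Q$. The stencil width is an integer $N$ with $2\le N\le1/h$.

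The first scheme truncates the Oliker–Prussner operator to the stencil (compare [A]). Put $m_x=\mu(x+[-h/2,h/2)^d)$ and
$$\partial_NU(x)=\{p:\ U(z)\ge U(x)+p\cdot(z-x)\ \text{ for all }z\in\mathcal G,\ |z-x|_\infty\le Nh\}.$$
Call $U:\mathcal G\to\mathbb R$ a *subsolution* if at every node
$$\nu(\partial_NU(x))\ge m_x,\qquad \partial_NU(x)\cap\overline B_R\ne\emptyset .$$

**Theorem 4.** Let $\mu$ have a bounded density supported in $Q$. Let $\nu=g\,dy$, where $\int\sup_{B_s(y)}g\,dy\le1+C_0s$ for $0<s\le1$.

Given a node $x_0$, there is a largest subsolution with $U(x_0)=0$. It satisfies $\nu(\partial_NU(x))=m_x$ for all $x\neq x_0$.

For *any* subsolution $U$, let $T_h$ equal an arbitrary point of $\partial_NU(x)\cap\overline B_R$ on the cell of $x$. Then $\|T_h-T\|_{L^1(\mu)}\le CN^{-1/2}$. If $\mu$ is nondegenerate on a connected set $X$, then
$$\|T_h-T\|_{L^1(\mu)}\le C\frac{\log N}{N},\qquad \operatorname{osc}_{\mathcal G\cap X}(U-u)\le C\frac{\log N}{N^{1/d}}.$$

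The hypothesis on $g$ holds if $g$ is Lipschitz on each of finitely many disjoint Lipschitz domains and zero elsewhere. So even for nonconvex or disconnected targets, the error of the map is bounded by the angular resolution $1/N$, up to a logarithm.

The second class of schemes approximates the determinant by the second differences
$$\Delta_eU(x)=h^{-2}\big(U(x+he)+U(x-he)-2U(x)\big).$$
Write $\Delta_h=\sum_i\Delta_{e_i}$, and let $\nabla_h$ be the centered gradient. Let $\mathcal E\subset\mathbb Z^d\cap[-N,N]^d$ contain all $e_i$ and all $e_i+e_j$ with $i\ne j$. Call $\mathcal D:[0,\infty)^{\mathcal E}\to[0,\infty)$ a *discrete determinant of resolution $\vartheta$* if:

- every direction is within angle $\vartheta$ of a line $\mathbb Re$ with $e\in\mathcal E$;
- $\mathcal D$ is nondecreasing and has convex superlevel sets;
- $\mathcal D((e\cdot Ae)_e)\le\det(A+\vartheta^2\|A\|I)$ for all symmetric $A\ge0$.

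**Theorem 5.** Let $\mu=f1_Q\,dx$ with $f$ Lipschitz and positive on $Q$. Let $\nu=g1_Y\,dy$ with $Y$ convex and $g\ge0$ Lipschitz on $\mathbb R^d$. Let $\sigma\ge\vartheta+\sqrt{Nh}$ be sufficiently small. Suppose $|U|\le C_0$ and, at all nodes farther than $Nh$ from $\partial Q$,
$$
\begin{gathered}
\Delta_eU\ge0\quad(e\in\mathcal E),\qquad \operatorname{dist}(\nabla_hU,Y)\le C_0(\sigma+h\Delta_hU),\\
\big(g(\nabla_hU)+C_0h\Delta_hU\big)\,\mathcal D((\Delta_eU)_e)\ge f-C_0\sigma .
\end{gathered}\tag{4}
$$
Put $\varepsilon=\sigma$ if $g>0$ on $\overline Y$, and $\varepsilon=\sqrt\sigma$ otherwise. Then on $Q'=[10\sigma,1-10\sigma]^d$ the multilinear interpolant $\bar U$ satisfies
$$\|\nabla\bar U-T\|_{L^1(Q')}\le C\ell(\varepsilon),\qquad \operatorname{osc}_{Q'}(\bar U-u)\le C\ell(\varepsilon^{1/d}).$$

Section 7 checks (4) for the explicit scheme in [H, §4]. I do not claim that the rates in Theorems 4 and 5 are optimal, or that they cover every scheme in the abstract class of [H].

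## 2. A weighted comparison inequality

The idea is as follows. Put $w=u-u'$. Moving mass by $h$ creates a duality gap of at most $h\|\nabla w\|_1+O(h^2)$. For every $r$, the gap is at least $r\|\nabla w\|_1-O(r^2)$. Taking $r$ to be a multiple of $h$ gives $\|\nabla w\|_1=O(h)$. Both bounds survive composition with an increasing function of $w$, which allows test functions in the style of Moser.

The lower bound on the gap and the unweighted form of Lemma 6 come from [CDM, M, F]. The matching upper bound and the weights are the new ingredients.

Let $\phi$ be $L$-Lipschitz on $B$ with $\phi+\frac L2|\cdot|^2$ convex, and let $\partial\phi$ be its Fréchet subdifferential. For $x\in\overline B_R$ and $0<r\le1$ put
$$E_r\phi(x)=r+\operatorname{diam}\partial\phi(\overline B_r(x)).$$
If $\phi$ is differentiable at $x$, integration along a segment gives
$$|\phi(x+z)-\phi(x)-\nabla\phi(x)\cdot z|\le|z|\,E_r\phi(x)\qquad(|z|\le r).\tag{5}$$

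**Lemma 6.** If $0\le\zeta\in BV(\mathbb R^d)$ is supported in $\overline B_R$, then $\int\zeta\,E_r\phi\,dx\le Cr\|\zeta\|_{BV}$.

*Proof.* Adding $\frac L2|\cdot|^2$, we may assume that $\phi$ is convex. We claim that
$$\operatorname{diam}\partial\phi(\overline B_r(x))\le Cr^{1-d}\Delta\phi(B_{4r}(x)).$$
Subtract a supporting affine function, so that $\phi\ge\phi(x)=0$. The mean $m(s)$ of $\phi$ over $\partial B_s(x)$ is convex, $m(0)=0$, and $m'(s)=c_ds^{1-d}\Delta\phi(B_s(x))$ for almost every $s$. Hence $m(3r)\le Cr^{2-d}\Delta\phi(B_{4r}(x))$. By subharmonicity, $0\le\phi\le Cm(3r)$ on $\overline B_{2r}(x)$. The slopes of $\phi$ on $\overline B_r(x)$ are therefore at most $Cm(3r)/r$, which proves the claim.

Take an even $\chi\in C_c^\infty(B_5)$ with $\chi\ge1_{B_4}$, and put $\eta=\zeta*r^{-d}\chi(\cdot/r)$. By Fubini,
$$\int\zeta\operatorname{diam}\partial\phi(\overline B_r(x))\,dx\le Cr\int\eta\,d\Delta\phi=-Cr\int\nabla\eta\cdot\nabla\phi\le Cr\,|D\zeta|(\mathbb R^d).\qquad\square$$

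In the setting of Theorem 1, let $\pi,\pi'$ be optimal plans, and put
$$w=u-u',\quad \tilde w=v'-v,\quad E_r=E_ru+E_ru',\quad \tilde E_r=E_rv+E_rv'.$$
The functions $w,\tilde w$ are $2L$-Lipschitz. By the definition of potentials,
$$\tilde w(y)\ge w(x)\ \text{ on }\operatorname{spt}\pi,\qquad \tilde w(y)\le w(x)\ \text{ on }\operatorname{spt}\pi'.\tag{6}$$
Add a constant to $u'$ and subtract it from $v'$ so that $0$ is a $\mu$-median of $w$. Then (6) gives $|w|,|\tilde w|\le M$ on $B$, with $M=M(L,R)$.

For continuous nondecreasing $\Phi$, (6) gives $\int\Phi(\tilde w)\,d\nu'\le\int\Phi(w)\,d\mu'$. Therefore
$$0\le\Gamma:=\int\big[\Phi(\tilde w(y))-\Phi(w(x))\big]d\pi\le\int\Phi(w)\,d(\mu'-\mu)+\int\Phi(\tilde w)\,d(\nu-\nu').\tag{7}$$

**Lemma 7.** Let $\omega:\mathbb R\to(0,\infty)$ and $r:[-M,M]\to(0,1]$ be continuous. Assume $r\ge16h$ and
$$\tfrac12\le\omega(s)/\omega(t)\le2\qquad\text{whenever }|t|\le M,\ |s-t|\le2Lr(t).$$
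Put
$$I=\int\omega(w)\,r(w)\,|\nabla w|\,d\mu,\qquad J=\int\omega(w)\,r(w)\,E_{r(w)}\,d\mu .$$
In case (B), define $\tilde I,\tilde J$ in the same way from $\tilde w,\tilde E,\nu$. In case (A), put $\tilde I=\tilde J=0$. Then, with $C=C(L)$,
$$I+\tilde I\le C(J+\tilde J)+C\varepsilon\int_{-M}^M\omega .$$

*Proof.* Use (7) with $\Phi'=\omega$.

*Lower bound.* For $\pi$-almost every $(x,y)$, both $u$ and $u'$ are differentiable at $x$, and $\nabla u(x)=\nabla_xb(x,y)$. Write $r=r(w(x))$. Choose $z$ with $|z|=r$ and $z\cdot\nabla w(x)=r|\nabla w(x)|$. Using $v'(y)\ge b(x+z,y)-u'(x+z)$ and (5), we get
$$
\begin{aligned}
D:=\tilde w(y)-w(x)&=u'(x)+v'(y)-b(x,y)\\
&\ge[b(x+z,y)-b(x,y)]-[u'(x+z)-u'(x)]\\
&\ge r|\nabla w(x)|-CrE_r(x).
\end{aligned}
$$
Since $D\ge0$ and $r|\nabla w|\le2Lr$,
$$\Phi(w+D)-\Phi(w)\ge\tfrac12\omega(w)\min(D,2Lr)\ge\tfrac12\omega(w)\,r\,(|\nabla w|-CE_r).$$
Hence $\Gamma\ge\frac12I-CJ$.

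In case (B), vary $y$ instead of $x$ and estimate $\Phi(\tilde w)-\Phi(\tilde w-D)$. This gives $\Gamma\ge\frac12\tilde I-C\tilde J$. In both cases,
$$\Gamma\ge\tfrac14(I+\tilde I)-C(J+\tilde J).$$

*Upper bound.* For almost every $x$ and all $x'$ with $|x'-x|\le h$, (5) gives
$$|\Phi(w(x'))-\Phi(w(x))|\le2h\,\omega(w)(|\nabla w|+E_r)\le\tfrac18\omega(w)\,r\,(|\nabla w|+E_r),$$
where the right sides are evaluated at $x$. Integrate against the coupling of $\mu$ and $\mu'$. The first term on the right of (7) is then at most $\frac18(I+J)+\varepsilon\int_{-M}^M\omega$.

In case (B), the same argument bounds the second term by $\frac18(\tilde I+\tilde J)+\varepsilon\int_{-M}^M\omega$. In case (A), this bound follows from the total variation hypothesis. Comparing the lower and upper bounds proves the lemma. $\square$

## 3. Proofs of Theorem 1 and Corollary 2

The left sides of (1)–(3) are bounded, and the hypotheses persist when $h$ and $\varepsilon$ increase. So we may assume that both are positive and small. In case (A), omit all terms with a tilde below.

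**Proof of (1).** Take $\omega=1$ and $r=16h+\sqrt\varepsilon$. Lemma 6 with $\zeta=1_{B_R}$ gives $J+\tilde J\le Cr^2$. Lemma 7 then gives $r\|\nabla w\|_{L^1(\mu)}\le Cr^2+C\varepsilon$, which is (1). $\square$

Now assume nondegeneracy. By the trace inequality, extension by zero is bounded from $W^{1,1}(X)$ to $BV(\mathbb R^d)$. So Lemma 6 gives
$$\int\zeta E_r\,d\mu\le Cr\int(\zeta+|\nabla\zeta|)\,d\mu\qquad\text{for all Lipschitz }\zeta\ge0.\tag{8}$$
In case (B), the same holds for $\tilde E_r$ and $\nu$. Below, $K\ge\max(4L,M+1)$ is a large constant, and $C$ does not depend on $K$ until $K$ is fixed.

**Proof of (2).** Put
$$\tau=16K(h+\varepsilon)\le1,\qquad \omega(t)=\frac1{\tau+|t|},\qquad r(t)=\frac{\tau+|t|}K .$$
Lemma 7 applies, and $\omega r=1/K$. Hence
$$\int|\nabla w|\,d\mu+\int|\nabla\tilde w|\,d\nu\le C\int E_{r(w)}\,d\mu+C\int\tilde E_{r(\tilde w)}\,d\nu+CK\ell(\varepsilon).\tag{9}$$

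Fix a Lipschitz function $\beta$ with $1_{[1,2]}\le\beta\le1_{[1/2,4]}$. For $j\ge0$ put
$$\zeta_j=\beta\Big(\frac{\tau+|w|}{2^j\tau}\Big),\qquad r_j=\min(1,2^{j+1}\tau/K).$$
Since $E_r$ increases with $r$, we have $E_{r(w)}\le\sum_j\zeta_jE_{r_j}$. The supports of the $\zeta_j$ have bounded overlap. On the support of $\zeta_j$ we have $2^j\tau\le2(\tau+|w|)$ and $2^j\tau|\nabla\zeta_j|\le C|\nabla w|$. Summing (8) over $j$ gives
$$\int E_{r(w)}\,d\mu\le\frac CK\int(\tau+|w|+|\nabla w|)\,d\mu,$$
and the same holds with tildes.

The Poincaré inequality on $X$ gives $\int|w|\,d\mu\le C\int|\nabla w|\,d\mu$. By (6), and by (7) with $\Phi(t)=t$,
$$\int|\tilde w|\,d\nu\le\int|w|\,d\mu+\int(\tilde w(y)-w(x))\,d\pi\le\int|w|\,d\mu+C(h+\varepsilon).$$
For large $K$, the gradient terms are absorbed into the left side of (9). This proves (2). $\square$

**Proof of (3).** Let $S$ be either the maximum or the minimum of $w$ on $\overline X$. For $16Kh\le\tau\le1$, put
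$$\omega(t)=e^{-|t-S|/\tau},\qquad r=\tau/K,\qquad \zeta=\omega(w),\qquad\tilde\zeta=\omega(\tilde w).$$
Lemma 7 applies because $e^{2L/K}<2$. We have $I=r\tau\int|\nabla\zeta|\,d\mu$ and $\int_{\mathbb R}\omega=2\tau$. By (8), $J\le Cr^2\int(\zeta+|\nabla\zeta|)\,d\mu$. The same holds with tildes. Divide by $r\tau$ and absorb the gradient terms. For large $K$ this gives
$$\int|\nabla\zeta|\,d\mu\le\frac CK\Big(\int\zeta\,d\mu+\int\tilde\zeta\,d\nu\Big)+\frac{CK\varepsilon}\tau.\tag{10}$$

We claim that $\int\tilde\zeta\,d\nu\le4\int\zeta\,d\mu+3\varepsilon$. If $S$ is the maximum, put $\Psi(t)=\min(1,e^{(t-S)/\tau})$. Then $\Psi\ge\omega$, and $\Psi(w)=\zeta$ on $X$. The function $\Psi$ is nondecreasing and changes by a factor of at most $2$ on intervals of length $2Lh$. The two couplings and (6) give
$$\int\Psi(\tilde w)\,d\nu\le2\int\Psi(\tilde w)\,d\nu'+\varepsilon\le2\int\Psi(w)\,d\mu'+\varepsilon\le4\int\zeta\,d\mu+3\varepsilon .$$
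If $S$ is the minimum, use the nonincreasing function $\Psi(t)=\min(1,e^{(S-t)/\tau})$. By (6), $\tilde\zeta(y)\le\Psi(\tilde w(y))\le\Psi(w(x))=\zeta(x)$ on $\operatorname{spt}\pi$. This proves the claim.

On $X$, $\zeta$ is a monotone function of $w$, so $e^{-|S|/\tau}$ is a median of $\zeta$. The Sobolev–Poincaré inequality gives
$$\|\zeta\|_{L^{d/(d-1)}(\mu)}\le e^{-|S|/\tau}+C\int|\nabla\zeta|\,d\mu .$$
On the other hand, $\zeta\ge e^{-2L}$ on the ball of radius $\tau$ about a point of $\overline X$ where $w=S$. This ball has $\mu$-measure at least $c\tau^d$. Inserting (10) and fixing $K$ large, we obtain
$$c\tau^{d-1}\le\|\zeta\|_{L^{d/(d-1)}(\mu)}\le2e^{-|S|/\tau}+C\varepsilon/\tau .$$
Take $\tau=K'(h+\varepsilon^{1/d})$, with $K'\ge16K$ so large that the last term is at most $\frac c2\tau^{d-1}$. Then $|S|\le\tau\log(C\tau^{1-d})$, which proves (3). $\square$

**Proof of Corollary 2.** Theorem 1 applies with $\varepsilon=0$ and $u'=u_h$. Draw $\xi\sim\mu$. If $\xi\in A_i$, put $\xi'=x_i$ and draw $\eta$ from $\pi_h$ conditioned on $x_i$. Then $(\xi',\eta)\sim\pi_h$, so $\nabla_xb(\xi',\eta)\in\partial u_h(\xi')$. Since $\nabla u(\xi)=\nabla_xb(\xi,T(\xi))$,
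$$c|\eta-T(\xi)|\le|\nabla_xb(\xi,\eta)-\nabla u(\xi)|\le|\nabla w(\xi)|+CE_h(\xi).$$
By (1) and Lemma 6, $\mathbb E|\eta-T(\xi)|\le Ch$. This bounds $W_1(\pi_h,\pi)$ and, by Jensen's inequality, $\|T_h-T\|_{L^1(\mu)}$. The $L^p$ bounds follow because both maps are bounded. The last assertion is (3). $\square$

## 4. Proof of Theorem 3

Let $f$ be the density of $\mu$. For distinct points $y_1,\dots,y_n$ and $\psi\in\mathbb R^n$, put
$$A_i(\psi)=\{x\in X:\ x\cdot y_i-\psi_i\ge x\cdot y_j-\psi_j\ \text{ for all }j\}.$$
Optimal transport from an absolutely continuous measure on $X$ to $\sum m_i\delta_{y_i}$, with all $m_i>0$, sends $A_i(\psi)$ to $y_i$ for a suitable $\psi$. The Brunn–Minkowski inequality has been applied to such cells before, for example in [NZ]. Here we apply it after extrapolating the weights.

**Lemma 8.** Let $\hat\mu\le(1+\varepsilon)\mu$ be a probability measure, with $0<\varepsilon\le1$. Let $A_i=A_i(\psi)$ and $\hat A_i=A_i(\hat\psi)$ satisfy $\mu(A_i)=\hat\mu(\hat A_i)=m_i>0$. Then, with $C$ independent of the points and masses,
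$$\sum_i\Big|\int_{A_i}x\,d\mu-\int_{\hat A_i}x\,d\hat\mu\Big|\le C\ell(\varepsilon).$$

*Proof.* For $0<s<1$, define $\psi^s$ by $\psi=s\psi^s+(1-s)\hat\psi$, and put $A_i^s=A_i(\psi^s)$. The inequalities defining the cells are linear in $(x,\psi)$, so
$$sA_i^s+(1-s)\hat A_i\subset A_i .$$
The Prékopa–Leindler inequality gives $m_i\ge\mu(A_i^s)^s\mu(\hat A_i)^{1-s}$. Since $\mu(\hat A_i)\ge e^{-\varepsilon}m_i$, we get $\mu(A_i^s)\le e^{\varepsilon/s}m_i$. The sets $A_i^s$ cover $X$, so
$$\sum_{i:\,A_i^s=\emptyset}m_i\le1-e^{-\varepsilon/s}\le\varepsilon/s .$$
Let $s_i$ be the infimum of those $s$ for which $A_i^s\neq\emptyset$, with $s_i=1$ if there are none. Then
$$\sum_im_is_i\le\int_0^1\min(1,\varepsilon/s)\,ds\le C\ell(\varepsilon).$$

Suppose $p\in A_i^s$. The homothety $H(x)=sp+(1-s)x$ maps $\hat A_i$ into $A_i$ and moves points by at most $2Rs$. By log-concavity, $f(Hx)\ge(\inf_X f/\sup_X f)^sf(x)$. Therefore
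$$\theta\,H_\#(\hat\mu|_{\hat A_i})\le\mu|_{A_i},\qquad\text{where }\ \theta=e^{-\varepsilon}(1-s)^d(\inf\nolimits_X f/\sup\nolimits_X f)^s\ge1-C(s+\varepsilon).$$
These two measures have masses $\theta m_i$ and $m_i$. So the $i$th term in the lemma is at most $C(s+\varepsilon)m_i$, and hence at most $C(s_i+\varepsilon)m_i$. The last bound is trivial when $s_i=1$. Summing over $i$ proves the lemma. $\square$

We turn to the theorem, assuming $h$ positive and small. Applying (3) in case (A) to $(\mu,\nu')$ and $(\mu',\nu')$, we reduce the uniform estimate to the case $\mu'=\mu$.

On $X$, the potential is unique up to a constant. By Arzelà–Ascoli and this uniqueness, it depends continuously, in the sup norm modulo constants, on the target in the weak topology. We may therefore approximate the coupling of $\nu$ and $\nu'$ by finitely supported ones, and assume that $\nu=\nu_0$ and $\nu'=\nu_1$, where
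$$\nu_t=\sum_im_i\delta_{y_i+t\xi_i},\qquad|\xi_i|\le h,$$
and the pairs $(y_i,\xi_i)$ are distinct. The atoms are then distinct for all but finitely many $t$.

Fix $x_0\in X$ and put $Z=X\cap B_h(x_0)$. Take $\varepsilon=ch^d\le\mu(Z)$ and
$$\hat\mu=(1+\varepsilon)\mu-\varepsilon\,\mu|_Z/\mu(Z).$$

Let $\mathcal M$ denote the optimal value of $\int x\cdot y\,d\pi$. The function $t\mapsto\mathcal M(\mu,\nu_t)$ is the maximum of the affine functions $\sum_i(y_i+t\xi_i)\cdot\int x\,d\mu_i$, over all decompositions $\mu=\sum\mu_i$ into measures of masses $m_i$. Its derivative is therefore $\sum_i\xi_i\cdot\int_{A_i}x\,d\mu$ for almost every $t$, where the $A_i$ are the optimal cells at time $t$. The same holds for $\hat\mu$. By Lemma 8,
$$\big|[\mathcal M(\hat\mu,\nu)-\mathcal M(\mu,\nu)]-[\mathcal M(\hat\mu,\nu')-\mathcal M(\mu,\nu')]\big|\le Ch\ell(\varepsilon)\le C\varepsilon\ell(h).\tag{11}$$

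If $\hat u$ is a potential for $(\hat\mu,\nu)$, duality gives
$$\int\hat u\,d(\hat\mu-\mu)\le\mathcal M(\hat\mu,\nu)-\mathcal M(\mu,\nu)\le\int u\,d(\hat\mu-\mu).$$
Since $\hat\mu\sim_{0,\varepsilon}\mu$, (3) gives $\operatorname{osc}_X(u-\hat u)\le C\ell(h)$. So the outer terms differ by at most $C\varepsilon\ell(h)$. The same holds for $\nu'$ and $u'$. Now (11) yields
$$\varepsilon\Big|\int w\,d\mu-\frac1{\mu(Z)}\int_Zw\,d\mu\Big|=\Big|\int w\,d(\hat\mu-\mu)\Big|\le C\varepsilon\ell(h).$$
As $w$ is Lipschitz, $|w(x_0)-\int w\,d\mu|\le C\ell(h)$. This proves the uniform estimate.

Finally, on each coordinate chord of $X$, the derivative of $u-u'$ is bounded and has total variation at most $C$. Integration by parts on the chords gives $\int_X|\nabla u-\nabla u'|^2\le C\operatorname{osc}_X(u-u')$. $\square$

## 5. Proof of Theorem 4

In this section and the next, we turn a discrete subsolution into an exact potential for nearby marginals and apply Theorem 1(A), with $R$ and $L$ enlarged. We use one elementary fact.

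**(∗)** Suppose a measure of mass at least $1-C\varepsilon$ and the probability measure $\nu$ are both dominated by one measure of mass at most $1+C\varepsilon$. Then the normalization of the first is within total variation distance $C'\varepsilon$ of $\nu$.

**Existence.** Take a potential for $(\sum m_x\delta_x,\nu)$ of the form $\max_{y\in\operatorname{spt}\nu}(x\cdot y-\psi(y))$. Its restriction to $\mathcal G$ is a subsolution.

Every subsolution satisfies $|U(x+he_i)-U(x)|\le Rh$. Limits of subsolutions are subsolutions, by the reverse Fatou lemma. The maximum of two subsolutions is also a subsolution. Hence those with $U(x_0)=0$ form a compact set with a largest element $U$.

Suppose $\nu(\partial_NU(x))>m_x$ at some $x\neq x_0$. Since $\nu$ does not charge hyperplanes, this strict inequality survives a small increase of $U(x)$. The sets $\partial_NU(z)$ with $z\ne x$ only grow under this change. This contradicts maximality.

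Now let $U$ be any subsolution. We may assume that $N$ is large. All the sets $\partial_NU(x)$ are nonempty, so $U$ is convex along every lattice line of step $he$ with $|e|_\infty\le N$. Hence
$$U(x+khe)\ge U(x)+kh\,p\cdot e\qquad(p\in\partial_NU(x),\ k\in\mathbb N,\ x+khe\in Q).\tag{12}$$

**Step 1: most nodes are touched from above.** We slide paraboloids, as in the Aleksandrov–Bakelman–Pucci argument. For $a\in[C_1/N,1-C_1/N]^d$, let $z\in\mathcal G$ maximize $U(z)-\frac N2|z-a|^2$. Let $G$ be the set of all maximizers, as $a$ varies.

Comparison with a node nearest to $a$ gives $|z-a|\le C/N$, because $U$ is Lipschitz and $h\le1/N$. Fix $C_1$ so large that $\operatorname{dist}(G,\partial Q)\ge2/N$. Every node is within $C/N$ of $G$.

Let $D_i^\pm$ be the one-sided difference quotients. Comparison of $z$ with $z\pm he_i$ gives
$$N^{-1}D_i^+U(z)-h/2\le z_i-a_i\le N^{-1}D_i^-U(z)+h/2 .$$
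Since $D_i^-U\le D_i^+U$, each node is a maximizer only for a set of $a$ of volume at most $h^d$. So $h^d\,\#G\ge1-C/N$. As $h^d\,\#\mathcal G=(1+h)^d$ and $m_x\le Ch^d$, we get
$$\sum_{x\notin G}m_x\le C/N.\tag{13}$$
For each $z\in G$, maximality also gives a vector $q$ such that
$$U(z')\le U(z)+q\cdot(z'-z)+\tfrac N2|z'-z|^2\qquad(z'\in\mathcal G).\tag{14}$$

**Step 2: local supporting planes are almost global.** Put $\theta=4d/N$. We claim that for $x,z\in G$ and $p\in\partial_NU(x)$,
$$U(z)\ge U(x)+p\cdot(z-x)-\tfrac\theta2|z-x|^2.\tag{15}$$
This is clear if $|z-x|_\infty\le Nh$. Otherwise put $k=\lceil|z-x|_\infty/(Nh)\rceil$, so that $kh\le2|z-x|_\infty/N\le2/N$.

Write $(z-x)/(kh)=\sum t_ee$ as a convex combination of the vertices of a unit lattice cube in $[-N,N]^d$. The points $z_e=x+khe$ satisfy $|z_e-z|_\infty\le kh$, so they lie in $\mathcal G$. Also $\sum t_ez_e=z$. By (12) and (14),
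$$U(x)+p\cdot(z-x)\le\sum_et_eU(z_e)\le U(z)+\tfrac N2d(kh)^2,$$
which proves (15).

**Step 3: a nearby transport problem.** For $x\in G$, put
$$W(x)=U(x)+\tfrac\theta2|x|^2,\qquad P_x=(\partial_NU(x)\cap\overline B_R)+\theta x,$$
and define
$$u'(\xi)=\max_{x\in G,\ y\in P_x}\big(W(x)+y\cdot(\xi-x)\big).$$
By (15), $u'=W$ on $G$ and $P_x\subset\partial u'(x)$. In particular, any two of the sets $P_x$ meet only within a hyperplane.

Let $\nu_x$ be the multiple of $\nu|_{\partial_NU(x)}$ that has mass $m_x$, translated by $\theta x$. The multiplier can be taken at most $1$, and $\nu_x$ is carried by $P_x$. So $\sum_{x\in G}\nu_x$ has density at most $\sup_{B_{C\theta}(y)}g$.

Normalize $\sum_{x\in G}\delta_x\otimes\nu_x$ to a probability measure, and call its marginals $\mu',\nu'$. By (13) and (∗),
$$\mu'\sim_{\sqrt d\,h,\;C/N}\mu,\qquad \nu'\sim_{0,\;C/N}\nu .$$
This plan is carried by the graph of $\partial u'$. Hence $u'$ and its Legendre transform over $B$ are potentials for $(\mu',\nu')$, and Theorem 1(A) applies.

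On the cell of a node in $G$, we have $|T_h-\nabla u'|\le C\theta+E_{\sqrt dh}u'$ almost everywhere. Lemma 6 and (13) give $\|T_h-\nabla u'\|_{L^1(\mu)}\le C/N$. Also $|U-u'|\le C/N$ on $\mathcal G$, since every node is within $C/N$ of $G$. The theorem now follows from (1)–(3). $\square$

## 6. Proof of Theorem 5

Put $Q_j=[j\sigma,1-j\sigma]^d$ and $S_j(x)=x+[-j\sigma,j\sigma]^d$. Since $Nh\le\sigma^2$, the inequalities (4) hold at all nodes in $Q_{1/2}$. So $\bar U$ is convex in each coordinate separately on $Q_1$.

Every continuous separately convex function $\phi$ on $S_4(x)$ satisfies
$$\operatorname{Lip}(\phi;S_2(x))\le Cm/\sigma,\qquad m:=\sigma^{-d}\int_{S_4(x)}|\phi|.\tag{16}$$
Indeed, $\phi$ is subharmonic, so $\phi\le Cm$ on $S_{7/2}$. Choose $x_1\in S_{1/4}$ with $\phi(x_1)\ge-Cm$. For $z\in S_3$, the value $\phi(x_1)$ is at most the mean of $\phi$ over the $2^d$ coordinate reflections of $z$ about $x_1$. These lie in $S_{7/2}$, so $|\phi|\le Cm$ on $S_3$. Convexity along coordinate lines now gives (16).

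**Step 1: a Lipschitz bound.** Boundedness and separate convexity give $|\nabla\bar U|\le C/\sigma$ on $Q_2$. By the second inequality in (4), $|\nabla\bar U|$ is bounded on each grid cell by the sum of $C(1+h\Delta_hU)$ over the vertices of that cell.

The sum of $h\Delta_{e_i}U$ telescopes along grid lines. So for $x\in Q_7$, the mean of $|\nabla\bar U|$ over $S_4(x)$ is at most $C(1+h/\sigma^2)\le C$. The Poincaré inequality and (16), applied to $\bar U$ minus its mean, give $|\nabla\bar U|\le C$ on $Q_5$.

**Step 2: oscillation of the gradient.** For $e=e_i$ and $e=e_i+e_j$, telescoping gives $h^d\sum\Delta_eU\le C$, where the sum runs over the nodes in $Q_{11/2}$. All terms are nonnegative. The identities
$$D_i^+D_j^++D_i^-D_j^-=\Delta_{e_i+e_j}-\Delta_{e_i}-\Delta_{e_j},\qquad D_i^+D_j^+-D_i^-D_j^-=hD_j^+\Delta_{e_i}+hD_i^-\Delta_{e_j}$$
give the same bound for the absolute values of the mixed differences near $Q_6$. So the distributional Hessian satisfies $|D^2\bar U|(Q_6)\le C$.

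For $x\in Q_{10}$, let $\kappa(x)$ be the diameter of the essential range of $\nabla\bar U$ on $S_2(x)$. Apply the Poincaré inequality twice, and apply (16) to $\bar U$ minus a suitable affine function. This gives $\kappa(x)\le C\sigma^{1-d}|D^2\bar U|(S_4(x))$. Therefore
$$\int_{Q_{10}}\kappa\le C\sigma.\tag{17}$$

**Step 3: a smooth convex subsolution.** We mollify, as in Krylov's method for concave equations [K]. Let $V=\bar U*\chi_\sigma$, where $\chi_\sigma$ is a standard mollifier supported in $B_\sigma$. Then $|D^kV|\le C\sigma^{1-k}$ on $Q_6$ for $1\le k\le4$.

We have $V(x)=\sum_z\lambda(x-z)U(z)$, where the weights are nonnegative, sum to $1$, and vanish unless $|x-z|_\infty\le\sigma+h$. This averaging commutes with $\Delta_e$ and $\nabla_h$. For $x\in Q_{10}$ and every contributing node $z$,
$$|\nabla_hU(z)-\nabla V(x)|+h\Delta_hU(z)\le C\kappa(x).$$
Since $\mathcal D$ has convex superlevel sets, (4) gives, on $Q_{10}$,
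$$\Delta_eV\ge0,\qquad\big(g(\nabla V)+C\kappa\big)\,\mathcal D((\Delta_eV)_e)\ge f-C\sigma .$$
Since the distance to $Y$ is convex, $\operatorname{dist}(\nabla_hV,Y)\le C_0(\sigma+h\Delta_hV)\le C\sigma$. Hence $\operatorname{dist}(\nabla V,Y)\le C\sigma$.

Taylor's formula gives
$$|\Delta_eV-e\cdot D^2V\,e|\le C|e|^2(Nh)^2\sigma^{-3}\le C\sigma|e|^2 .$$
Choose $e\in\mathcal E$ within angle $\vartheta$ of a lowest eigenvector of $D^2V$. Then
$$\lambda_{\min}(D^2V)\ge-C\sigma-2\vartheta^2\|D^2V\|\ge-C\sigma .$$
So for a suitable $C$, the matrix $A=D^2V+C\sigma I$ is positive definite and satisfies $e\cdot Ae\ge\Delta_eV$ for all $e\in\mathcal E$. Also $\vartheta^2\|A\|\le C\sigma$. The monotonicity and consistency of $\mathcal D$ give $\mathcal D((\Delta_eV)_e)\le\det(D^2V+C_2\sigma I)$ for a large constant $C_2$.

Thus $\phi=V+\frac12C_2\sigma|x|^2$ is smooth and uniformly convex on $Q_{10}$. Its gradient takes values in the $C\sigma$-neighborhood $Y'$ of $Y$, and
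$$\big(g(\nabla\phi)+C(\sigma+\kappa)\big)\det D^2\phi\ge f-C\sigma.\tag{18}$$

**Step 4: a nearby transport problem.** Put $\hat g=(g+\varepsilon)1_{Y'}$ and $\gamma=\inf_{Y'}\hat g$. In both cases of the theorem, $\int\hat g\le1+C\varepsilon$ and $\sigma/\gamma\le C\varepsilon$. Define
$$\hat f=1_{Q_{10}}\,\frac{f-C\sigma}{1+C(\sigma+\kappa)/\gamma},$$
with $C$ as in (18). Then $0\le\hat f\le f$, and $\int\hat f\ge1-C\varepsilon$ by (17). By (18) and a change of variables, $(\nabla\phi)_\#(\hat f\,dx)\le\hat g\,dy$.

Let $\mu'$ be the normalization of $\hat f\,dx$, and let $\nu'=(\nabla\phi)_\#\mu'$. By (∗), $\mu'\sim_{0,C\varepsilon}\mu$ and $\nu'\sim_{0,C\varepsilon}\nu$. The supremum of the tangent planes of $\phi$ extends $\phi$ to a potential for $(\mu',\nu')$, so (2) and (3) apply to $\phi$.

Finally, $|\bar U-\phi|\le C\sigma$ and $|\nabla\bar U-\nabla\phi|\le\kappa+C\sigma$ almost everywhere on $Q_{10}$. Together with (17), this proves the theorem. $\square$

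## 7. Application to Hamfeldt's scheme

The scheme of [H, §4] is two-dimensional and uses the operator of [BCM], with second differences normalized as above. A superbase is a triple $(e,e',e'')$ in $\mathbb Z^2$ with sum zero and $\det(e,e')=1$. The operator $\mathcal D(a)$ is the minimum, over the superbases in the stencil, of the area of
$$\{p:\ 2|p\cdot e|\le a_e,\ \ 2|p\cdot e'|\le a_{e'},\ \ 2|p\cdot e''|\le a_{e''}\}.$$

This operator is nondecreasing, and $\mathcal D^{1/2}$ is concave by Brunn–Minkowski. For $A>0$, it equals $\det A$ whenever the stencil contains a superbase whose vectors have pairwise nonpositive $A$-inner products [BCM]. Lagrange reduction gives such a superbase with lengths at most $2(\|A\|\|A^{-1}\|)^{1/2}$. Applying this to $A+CN^{-2}\|A\|I$ gives the consistency condition with $\vartheta=C/N$. Every primitive vector in the stencil belongs to one of its superbases, so the direction condition holds too.

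Take the signed distance as the defining function of $Y$, and let $h^\alpha$ be the shift used in [H]. Since $f>0$ on $Q$, the Monge–Ampère inequality of the scheme forces all the areas above to be positive for small $h$. Hence $\Delta_eU>0$ for all $e\in\mathcal E$. The two Lax–Friedrichs inequalities of the scheme then give the rest of (4), with
$$\sigma=C/N+\sqrt{Nh}+h^\alpha .$$
The bound $|U|\le C_0$ is the stability statement of [H]. The cube $Q'$ omits the boundary layer created by the scheme's artificial Dirichlet condition.

In particular, take $N\approx h^{-1/3}$ and $\alpha\ge1/3$. If $g>0$ on $\overline Y$, the computed maps have $L^1(Q')$ error $O(h^{1/3}\log(1/h))$. If $g$ may vanish, the error is $O(h^{1/6}\log(1/h))$.
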